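\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\iip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vspan}{span}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Rigidity and intrinsically homogeneous hypersurfaces]{Isometric rigidity and intrinsically homogeneous hypersurfaces in symmetric spaces}
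\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a simply connected symmetric space without Euclidean factor, and let $\delta(M)$ be the least rank of a nonzero element of its isotropy algebra. We prove that every submanifold of codimension less than $\delta(M)/14$ is determined up to congruence by its induced metric, and that this fails in codimension $\delta(M)-1$. We also prove that all hypersurfaces are rigid in every irreducible $M$ of dimension at least $64$ other than the real and complex space forms. This yields the classification of the hypersurfaces of these spaces whose induced metric is locally homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

A connected hypersurface $S$ of a Riemannian manifold $M$ can be homogeneous in two senses. It is \emph{homogeneous} if it is an orbit of a closed group of isometries of $M$, which then acts with cohomogeneity one. It is \emph{intrinsically homogeneous} if any two of its points have neighborhoods that are isometric in the induced metric. The first property implies the second. The converse is a question of rigidity, since it asks whether the local isometries of $S$ extend to $M$. Here an isometric immersion into $M$ is called \emph{rigid} if every other isometric immersion of the same manifold into $M$ differs from it by an isometry of $M$.

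Homogeneous hypersurfaces in symmetric spaces are now well understood. Kollross \cite{Kol} classified them in the irreducible spaces of compact type. For the noncompact type, Berndt and Tamaru \cite{BT} developed a structure theory, which was applied to spaces of rank two in \cite{BT,BD,Sol} and refined in \cite{DDO}. Sanmart\'in-L\'opez and Solonenko \cite{SS} completed the classification, and spaces of mixed type are treated in \cite{OST}.

Much less is known about intrinsic homogeneity. In real space forms it was studied by Kobayashi \cite{Kob}, Nagano and Takahashi \cite{NT}, and Takahashi \cite{Tak}. The relevant rigidity theorems there are those of Beez and Killing for hypersurfaces and of Allendoerfer \cite{All} in higher codimension (see \cite{DT}). Both assume that the second fundamental form is sufficiently nondegenerate. Rigidity theorems for real hypersurfaces of complex projective spaces were obtained by Suh and Takagi \cite{ST} and by Choe, Kim, Kim, and Takagi \cite{CKKT}. In general symmetric spaces, the closest results known to us are the classification of Einstein hypersurfaces in irreducible spaces by Nikolayevsky and Park \cite{NP} and the recent classification of locally symmetric hypersurfaces by Kim, Nikolayevsky, and Tojeiro \cite{KNT}.

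In this article we show that in most symmetric spaces rigidity holds with no assumption on the submanifold except a bound on its codimension. The bound is expressed through the least rank $\delta(M)$ of a nonzero element of the isotropy algebra of $M$. For example, $\delta(M)=2n-2$ for $M=\mathrm{SL}(n,\R)/\mathrm{SO}(n)$. Our main result, Theorem \ref{thm:main}, says that \emph{every submanifold of codimension less than $\delta(M)/14$ is rigid, whereas every $M$ contains a nonrigid submanifold of codimension $\delta(M)-1$}. The first codimension in which rigidity fails is thus determined, up to a universal factor, in all symmetric spaces without Euclidean factor. For hypersurfaces we go further. By Theorem \ref{thm:hyp}, \emph{all hypersurfaces are rigid in an irreducible symmetric space of dimension at least $64$, unless it is a real or complex space form}. These exceptions are necessary, as they have $\delta=2$. It follows that in all the other spaces of this range an intrinsically homogeneous hypersurface is an open part of a homogeneous one (Theorem \ref{thm:hom}), so the lists in \cite{Kol,SS} also solve the intrinsic classification problem.

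The proof rests on the tensor $(R(x,y)z)^\perp$, which vanishes in a real space form but has large rank when $\delta(M)$ is large. Given two isometric immersions, this tensor appears both in their Codazzi equations and in the derivative of their Gauss equations. These two equations confine it, up to terms of small rank, to mutually orthogonal subspaces of the sum of the normal spaces, and this forces the second fundamental forms to agree. Differentiating the Gauss equation is a classical idea (see \cite{Tho,BBG}), and the use of a linear map of maximal rank comes from Moore's theory of flat bilinear forms \cite{Moo}. The nonrigid examples are modeled on the ruled real hypersurfaces of complex space forms (see \cite{LR}).

The constants $14$ and $64$ are not claimed to be optimal. We do not know whether rigidity holds in every codimension below $\delta(M)-1$. Our results on hypersurfaces leave out finitely many irreducible spaces of small dimension, among them $\mathrm{SL}(3,\Hq)/\mathrm{Sp}(3)$ and $\mathrm{SO}(5,\C)/\mathrm{SO}(5)$ from \cite{Sol}.

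Section \ref{sec:prelim} contains estimates for $\delta(M)$, the basic identities for a pair of isometric immersions, and a congruence criterion. Sections \ref{sec:main}, \ref{sec:hyp}, and \ref{sec:hom} prove the three theorems in the order above.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $M$ and $M'$ are simply connected Riemannian symmetric spaces without Euclidean factor. Unless stated otherwise, they may be reducible and may have factors of both types. We refer to \cite{Hel} for symmetric spaces and to \cite{DT} for submanifold geometry.

\subsection{Ranks in the isotropy algebra}
Fix $o\in M$ and put $\pp=T_oM$. Let $R$ be the curvature tensor, and write $R(x,y,z,u)=\ip{R(x,y)z}{u}$. We identify a skew-symmetric endomorphism $T$ with the $2$-form $\ip{T\,\cdot}{\cdot}$, and we say that $T$ \emph{vanishes on} a subspace $H$ if this form is zero on $H\times H$. A $2$-form that vanishes on a subspace of codimension $c$ has rank at most $2c$. Restricting a $2$-form to a subspace of codimension $c$ lowers its rank by at most $2c$.

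The tensor $R$ is a self-adjoint operator on $\Lambda^2\pp$. Its image $\kk$ is the isotropy algebra at $o$, and it consists of all skew-symmetric endomorphisms of $\pp$ that annihilate $R$. We define
$$
\delta(M)=\min\{\rk T \mid T\in\kk,\ T\ne0\}.
$$
Thus $\delta(M)$ is the least codimension of a component of the zero set of a nonzero Killing field.

\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item Let $H\subseteq\pp$ be a subspace. Then $R(\Lambda^2H)=\kk$ if and only if no nonzero element of $\kk$ vanishes on $H$. This is the case if $2\codim H<\delta(M)$.
\item If $\nu\in\pp$ is nonzero, then $\pp^\nu=\{z\mid R(z,\nu)=0\}$ has codimension at least $\delta(M)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $R$ is invertible on $\kk$, and $T\in\kk$ is orthogonal to $R(\Lambda^2H)$ exactly when $R(T)$ vanishes on $H$. This proves (1). For $x,y\in\pp^\nu$, the Bianchi identity gives $R(x,y)\nu=0$. Hence every $R(z,\nu)$ vanishes on $\pp^\nu$. One of these forms is nonzero because $M$ has no Euclidean factor, and (2) follows.
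\end{proof}

By a \emph{Grassmannian} we mean the simply connected Grassmannian of $r$-planes in $\F^{r+n}$, where $r\leqslant n$ and $\F\in\{\R,\C,\Hq\}$, or its noncompact dual. In this case $\pp$ is the space of $r\times n$ matrices over $\F$. An element $T=(T_1,T_2)$ of $\kk$ is a pair of skew-Hermitian matrices acting by $x\mapsto T_1x-xT_2$. Up to a nonzero constant factor,
\begin{equation}\label{eq:grass}
R(x,y)=(xy^*-yx^*,\ x^*y-y^*x).
\end{equation}
Put $d=\dim_\R\F$. The \emph{real and complex space forms} are the Grassmannians with $r=1$ and $d\leqslant2$. If the matrices $T_1,T_2$ have ranks $r_1,r_2$ over $\F$, then splitting $\F^r$ and $\F^n$ into their kernels and images shows that
\begin{equation}\label{eq:rank}
\rk T\geqslant d\,\bigl(r_1(n-r_2)+r_2(r-r_1)\bigr).
\end{equation}

\begin{proposition}\label{prop:table}
Let $M$ be irreducible of dimension at least $64$. If $M$ is not a Grassmannian, then $\delta(M)\geqslant16$. If $M$ is a Grassmannian but not a real or complex space form, then $\delta(M)\geqslant4$.
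\end{proposition}

\begin{proof}
By duality we may assume that $M$ is compact. A nonzero $T\in\kk$ lies in a maximal abelian subalgebra. Its rank is the number of weights of $\pp\otimes\C$, counted with multiplicity, that are nonzero at $T$. For the classical spaces, let $a\geqslant1$ be the number of standard coordinates $\varepsilon_i$ that are nonzero at $T$.

For $\mathrm{SU}(n)/\mathrm{SO}(n)$, $\mathrm{SU}(2n)/\mathrm{Sp}(n)$, $\mathrm{Spin}(n)$, and $\mathrm{Sp}(n)$, the algebra $\kk$ has rank $m\geqslant5$. The weights include $\pm\varepsilon_i\pm\varepsilon_j$ for $i<j\leqslant m$, and at least $4a(m-a)+a(a-1)$ of these are nonzero at $T$. This expression is concave in $a$, and it is at least $16$ for $a=1$ and for $a=m$.

For $\mathrm{SU}(n)$ we have $n\geqslant9$, and at least $2(n-1)$ of the weights $\varepsilon_i-\varepsilon_j$ are nonzero at $T$.

For $\mathrm{SO}(2n)/\mathrm{U}(n)$ and $\mathrm{Sp}(n)/\mathrm{U}(n)$ we have $n\geqslant9$ and $n\geqslant8$, and the weights are $\pm(\varepsilon_i+\varepsilon_j)$ with $i<j$ and $i\leqslant j$, respectively. At least $a(n-a)+a(a-2)/4$ of the sums with $i<j$ are nonzero at $T$, and this number exceeds $n-2$ by concavity. So $\rk T$ is at least $2(n-1)$ in the first case and $2n$ in the second.

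The kernel of $T$ is tangent to a proper totally geodesic submanifold. In an exceptional space of dimension at least $64$, every such submanifold has codimension at least $24$, by the table of indices in \cite{BO}.

Finally, let $M$ be a Grassmannian. If $T_2$ is central in the matrix algebra, then $T$ acts on all columns in the same way and $\rk T\geqslant n\geqslant4$. Otherwise the eigenvalues of $T_2$ have multiplicity at most $n-2$, $n-1$, or $2n-2$ on $\C^n$, $\C^n$, or $\C^{2n}$, for $\F=\R,\C,\Hq$. This gives $\rk T\geqslant2r$, $2r$, or $4r$, respectively.
\end{proof}

\subsection{Pairs of isometric immersions}
Let $S$ be a connected Riemannian manifold, and let $f\colon S\to M$ and $f'\colon S\to M'$ be smooth isometric immersions. They are \emph{congruent} if $f'=F\circ f$ for some isometry $F\colon M\to M'$. Write $V=TS$ and $f^*TM=V\oplus N$. Let $D$ be the induced connection on this bundle and $\alpha$ the second fundamental form. We regard $R$ as a $D$-parallel tensor on $V\oplus N$ and $\kk$ as a $D$-parallel subbundle of $\so(V\oplus N)$. Primes denote the same objects for $f'$. Bundles and their fibers are denoted by the same letters.

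We give $\NN=N\oplus N'$ the sum of the normal connections and the indefinite inner product $\iip{(\nu,\nu')}{(\mu,\mu')}=\ip{\nu}{\mu}-\ip{\nu'}{\mu'}$. For $x,y,z\in V$, put
$$
\beta(x,y)=\bigl(\alpha(x,y),\alpha'(x,y)\bigr),\qquad
\tau(x,y)z=\bigl((R(x,y)z)^\perp,(R'(x,y)z)^\perp\bigr).
$$
We thus have linear maps $\beta_w=\beta(w,\cdot)$ and $\tau(\omega)$ from $V$ to $\NN$, for $w\in V$ and $\omega\in\Lambda^2V$. Let $\Omega$ be the restriction of the $4$-tensor $R-R'$ to $V$. The Gauss and Codazzi equations of $f$ and $f'$ give
\begin{align}
\Omega(x,y,z,u)&=\iip{\beta(x,z)}{\beta(y,u)}-\iip{\beta(y,z)}{\beta(x,u)},\label{eq:gauss}\\
\tau(x,y)z&=(\nabla_x\beta)(y,z)-(\nabla_y\beta)(x,z).\label{eq:codazzi}
\end{align}

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item If $w,z,u\in V$ and $x,y\in\ker\beta_w\cap\ker\beta_z\cap\ker\beta_u$, then
$$\iip{\beta(w,u)}{\tau(x,y)z}=\iip{\beta(w,z)}{\tau(x,y)u}.$$
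\item Let $K\subseteq V$ and $L\subseteq\NN$ be smooth subbundles over an open set such that $\beta(V,K)\subseteq L$. If $z\in K$ and $x,y\in K\cap\ker\beta_z$, then $\tau(x,y)z\in L$.
\item Suppose that $\Omega=0$ at a point, and let $b=\tau(\omega)$ at that point. Then $\iip{bu}{\tau(x,y)z}=0$ for all $u\in V$ and $x,y,z\in\ker b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a linear map $b\colon V\to\NN$, define
\begin{align*}
(b*\tau)(x,y,z,u)={}&\iip{bu}{\tau(x,y)z}-\iip{bz}{\tau(x,y)u}\\
&+\iip{by}{\tau(z,u)x}-\iip{bx}{\tau(z,u)y}.
\end{align*}

(1) Since $R$ and $R'$ are parallel and $D_wx=\nabla_wx+\alpha(w,x)$, we have $\nabla_w\Omega=\beta_w*\tau$. On the other hand, every term in the derivative of the right-hand side of \eqref{eq:gauss} has one of the factors $\beta(x,z)$, $\beta(y,z)$, $\beta(x,u)$, $\beta(y,u)$. These all vanish, so $(\beta_w*\tau)(x,y,z,u)=0$. As $\beta_wx=\beta_wy=0$, this is the assertion.

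(2) Extend $y$ and $z$ to sections of $K$. Then
$$(\nabla_x\beta)(y,z)=\nabla_x(\beta(y,z))-\beta(\nabla_xy,z)-\beta(y,\nabla_xz).$$
The last two terms lie in $L$. So does the first, because $\beta(y,z)$ is a section of $L$ that vanishes at the given point. The same holds with $x$ and $y$ interchanged, and \eqref{eq:codazzi} applies.

(3) The endomorphisms $R(\omega)$ and $R'(\omega)$ annihilate $R$ and $R'$, respectively. Evaluate these two identities on four vectors of $V$ and subtract. The terms involving the $V\times V$ blocks of $R(\omega)$ and $R'(\omega)$ cancel because $\Omega=0$. What remains is $\tau(\omega)*\tau=0$.
\end{proof}

We will also use two standard facts from linear algebra. The first is the basic lemma on regular elements from \cite{Moo}.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item Let $b$ have maximal rank in a linear space $\mathcal B$ of linear maps. Then $\tilde b(\ker b)\subseteq\im b$ for every $\tilde b\in\mathcal B$.
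\item Let $B_1,B_2$ be linear maps such that $B_1v$ and $B_2v$ are linearly dependent for every $v$. Then $B_1$ and $B_2$ are linearly dependent, or their images lie in a common line.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, $b+t\tilde b$ would have larger rank than $b$ for small $t\neq0$. In (2), suppose that $\rk B_1\geqslant2$, and write $B_2v=\lambda(v)B_1v$ for $v\notin\ker B_1$. If $B_1v$ and $B_1v'$ are independent, then $\lambda(v)=\lambda(v+v')=\lambda(v')$. Hence $\lambda$ is constant. The case $\rk B_2\geqslant2$ is symmetric, and the remaining case is clear.
\end{proof}

\subsection{A congruence criterion}
The next result reduces congruence to pointwise conditions.

\begin{proposition}\label{prop:criterion}
Suppose that $f$ and $f'$ have codimension at most $q$, that $\delta(M)>2q$ and $\delta(M')>2q$, and that the following conditions hold at every point of $S$:
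\begin{enumerate}
\item[(a)] $\Omega=0$;
\item[(b)] $\tau$ takes values in the graph of a linear isometry $g$ of $N$ onto $N'$;
\item[(c)] for every subspace $K\subseteq V$ of codimension at most $q$, the vectors $(R(x,y)z)^\perp$ with $x,y\in V$ and $z\in K$ span $N$.
\end{enumerate}
Then $f$ and $f'$ are congruent.
\end{proposition}

\begin{proof}
By (c), $g$ is unique at each point and is therefore a smooth bundle map. We use it to identify $N'$ with $N$.

We first show that $R=R'$. No nonzero element of $\kk$ or $\kk'$ vanishes on $V$, so $R(\Lambda^2V)=\kk$ and $R'(\Lambda^2V)=\kk'$ by Lemma \ref{lem:delta}. By (a) and (b), the rule $R(\omega)\mapsto R'(\omega)$, for $\omega\in\Lambda^2V$, defines a linear bijection $T\mapsto T'$ from $\kk$ to $\kk'$ with $T-T'\in\so(N)$. Moreover, $T'$ is the only element of $\kk'$ with the same $V\times V$ block as $T$.

Let $T_1,T_2\in\kk$. Put $u_i=T_i-T_i'$, and let $a_i\colon V\to N$ be the off-diagonal block of $T_i$. The brackets $[T_1,T_2]$ and $[T_1',T_2']$ have the same $V\times V$ block, so $[T_1,T_2]'=[T_1',T_2']$. Comparing their off-diagonal blocks gives $u_1a_2=u_2a_1$. Hence $u_1a_2z=0$ for all $z\in\ker a_1$ and all $T_2$, and (c) yields $u_1=0$. Thus $\kk=\kk'$, and $R=R'$ on $\Lambda^2V$. The self-adjoint operator $R-R'$ then has image in $\kk$ and orthogonal to $\Lambda^2V$, so it is zero.

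Now $R$ is parallel for both $D$ and $D'$. Therefore $D_w-D'_w$ annihilates $R$ and lies in $\kk$. It vanishes on $V$, since both connections induce the Levi-Civita connection of $S$. Hence $D=D'$.

We finish with the usual uniqueness argument (compare \cite{ET}). At a point $p\in S$, the map $\mathrm{id}\oplus g$ preserves curvature, so it is the differential of an isometry $F\colon M\to M'$. Since $\mathrm{id}\oplus g$ is parallel, the curves $F\circ f\circ\gamma$ and $f'\circ\gamma$ have the same development for every curve $\gamma$ starting at $p$. So they coincide.
\end{proof}

\section{Rigidity of submanifolds of low codimension}\label{sec:main}

This section locates the codimension in which rigidity begins to fail.

\begin{theorem}\label{thm:main}
Let $M$ and $M'$ be simply connected symmetric spaces without Euclidean factor.
\begin{enumerate}
\item If $\delta(M)>14q$ and $\delta(M')>14q$, then any two isometric immersions $f\colon S\to M$ and $f'\colon S\to M'$ of codimension at most $q$ are congruent. In particular, the metric of $S$ determines the ambient space as well as the immersion.
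\item There is a connected Riemannian manifold with two noncongruent isometric immersions into $M$ of codimension $\delta(M)-1$.
\end{enumerate}
\end{theorem}

We deduce (1) from a more general statement, which will be needed again for hypersurfaces. We say that an immersion of codimension at most $q$ satisfies $(*_q)$ if the following holds at every point:
\begin{quote}
for every nonzero $\nu\in N$ and every subspace $K\subseteq V$ of codimension at most $2q$, there is $z\in K$ such that the $2$-form $R(z,\nu)|_V$ has rank greater than $12q$.
\end{quote}

\begin{proposition}\label{prop:star}
If $f$ and $f'$ satisfy $(*_q)$ and $\delta(M),\delta(M')>2q$, then $f$ and $f'$ are congruent.
\end{proposition}

\begin{proof}
For $z\in V$ and $e\in\NN$, define a $2$-form on $V$ by
$$\tau_{z,e}(x,y)=\iip{e}{\tau(x,y)z}.$$
It equals $R(z,\nu)|_V$ for $e=(\nu,0)$ and $-R'(z,\nu')|_V$ for $e=(0,\nu')$. Call a subspace $P\subseteq\NN$ \emph{negligible} if there is $K\subseteq V$ of codimension at most $2q$ such that $\rk\tau_{z,e}\leqslant12q$ for all $z\in K$ and $e\in P$. By $(*_q)$, a negligible subspace meets both $N$ and $N'$ trivially. Hence
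\begin{equation}\label{eq:negl}
\dim P\leqslant\min(\dim N,\dim N').
\end{equation}
Every subspace $L\subseteq\NN$ satisfies $\dim L+\dim L^\perp=\dim N+\dim N'$. So \eqref{eq:negl} has the following consequence:
\begin{equation}\label{eq:lagr}
\text{if $L+L^\perp$ is negligible, then $L=L^\perp$ is the graph of an isometry $N\to N'$.}
\end{equation}
We now check the conditions of Proposition \ref{prop:criterion}. Condition (c) follows at once from $(*_q)$.

\textit{Condition} (a). Let $l\leqslant2q$ be the maximal rank of the maps $\beta_w$ at a point. This function is lower semicontinuous, so it is locally constant on a dense open set. It suffices to prove that $\Omega=0$ at a point $p$ of that set.

Take $w\in V_p$ with $\rk\beta_w=l$ and extend it to a vector field. Near $p$, the spaces $K=\ker\beta_w$ and $L=\im\beta_w$ form smooth subbundles, and $\beta(V,K)\subseteq L$ by Lemma \ref{lem:linear}(1). Let $z\in K$.
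\begin{itemize}
\item If $e\in L^\perp$, then $\tau_{z,e}$ vanishes on $K\cap\ker\beta_z$ by Lemma \ref{lem:identities}(2).
\item If $e=\beta(w,u)\in L$, then $\tau_{z,e}$ vanishes on $K\cap\ker\beta_z\cap\ker\beta_u$ by Lemma \ref{lem:identities}(1), because $\beta(w,z)=0$.
\end{itemize}
So for every $e\in L+L^\perp$, the form $\tau_{z,e}$ vanishes on a subspace of codimension at most $3l\leqslant6q$. Thus $L+L^\perp$ is negligible. By \eqref{eq:lagr}, $L=L^\perp$ and $l=\dim N=\dim N'\leqslant q$.

Now let $w_1,w_2\in V_p$ both give rank $l$, with kernels $K_i$ and images $L_i$. The subspace $K_1\cap K_2$ has codimension at most $2q$. Let $z\in K_1\cap K_2$ and $e=\beta(w_1,u_1)+\beta(w_2,u_2)$. By Lemma \ref{lem:identities}(1), $\tau_{z,e}$ vanishes on
$$K_1\cap K_2\cap\ker\beta_z\cap\ker\beta_{u_1}\cap\ker\beta_{u_2},$$
which has codimension at most $5q$. So $L_1+L_2$ is negligible, and $L_1=L_2$ by \eqref{eq:negl}. The vectors $w$ with $\rk\beta_w=l$ are dense in $V_p$. Hence $\beta$ takes all its values in one isotropic subspace, and \eqref{eq:gauss} gives $\Omega=0$.

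\textit{Condition} (b). We argue in the same way at an arbitrary point, with the maps $\tau(\omega)$ in place of $\beta_w$. Let $b=\tau(\omega)$ have maximal rank, and put $K=\ker b$ and $L=\im b$. For $x,y,z\in K$, the vector $\tau(x,y)z$ lies in $L$ by Lemma \ref{lem:linear}(1) and in $L^\perp$ by Lemma \ref{lem:identities}(3). So $\tau_{z,e}$ vanishes on $K$ for all $z\in K$ and $e\in L+L^\perp$. By \eqref{eq:lagr}, $L$ is the graph of an isometry, and $\codim K\leqslant q$.

For two maps $\tau(\omega_1),\tau(\omega_2)$ of maximal rank, $\tau_{z,e}$ vanishes on $K_1\cap K_2$ whenever $z\in K_1\cap K_2$ and $e\in L_1+L_2$. Hence $L_1+L_2$ is negligible and $L_1=L_2$. By density, $\tau$ takes all its values in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) It suffices to check $(*_q)$. Let $\nu\in N$ be nonzero, and let $K\subseteq V$ have codimension at most $2q$. Then $K$ has codimension at most $3q<\delta(M)/2$ in $V\oplus N$. By Lemma \ref{lem:delta}(2), there is $z\in K$ with $R(z,\nu)\ne0$. This element of $\kk$ has rank greater than $14q$, so its restriction to $V$ has rank greater than $12q$. The same argument applies to $f'$.

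(2) Let $T\in\kk$ have rank $\delta(M)$. View it in the isometry algebra $\mathfrak g=\kk\oplus\pp$, whose elements we identify with Killing fields. The component $B$ of the zero set of $T$ through $o$ is totally geodesic of codimension $\delta(M)$. Choose $Y\in[T,\mathfrak g]$ with $Y_o\ne0$. Then $Y$ is normal to $B$ along $B$. Let $U\subseteq B$ be a connected neighborhood of $o$ on which $Y$ has no zeros.

Given a smooth function $\varphi\colon\R\to\R$ with $\varphi(0)=0$, put $Y_t=\Ad(\exp\varphi(t)T)Y$. Let $h(t)$ be the curve of isometries with $h^{-1}\dot h=Y_t$ and $h(0)=\mathrm{id}$. Define
$$f_\varphi\colon\R\times U\to M,\qquad f_\varphi(t,p)=h(t)p.$$
The isometries $\exp sT$ fix $B$ pointwise. Hence $(Y_t)_p$ is normal to $B$ and has the same length as $Y_p$. So $f_\varphi$ is an immersion of codimension $\delta(M)-1$, and its induced metric $|Y_p|^2dt^2+g_B$ does not depend on $\varphi$.

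The curve $t\mapsto f_\varphi(t,o)$ has acceleration $(\nabla_YY)_o+\varphi'(0)\,T(Y_o)$ at $t=0$. The vector $T(Y_o)$ is nonzero and is orthogonal to $T_oB$ and to $Y_o$. Therefore the length of $\alpha(\partial_t,\partial_t)$ at $(0,o)$ tends to infinity with $\varphi'(0)$. For large $\varphi'(0)$, the immersion $f_\varphi$ is not congruent to $f_0$.
\end{proof}

\section{Rigidity of hypersurfaces}\label{sec:hyp}

Theorem \ref{thm:main} misses the Grassmannians of small rank, for which $\delta$ stays bounded as the dimension grows. We now treat their hypersurfaces.

\begin{theorem}\label{thm:hyp}
Let $M$ be a simply connected irreducible symmetric space of dimension at least $64$ that is not a real or complex space form. Then any two isometric immersions $f,f'\colon S\to M$ of codimension one are congruent.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:table} and Theorem \ref{thm:main}, we may assume that $M$ is a Grassmannian, and then $\delta(M)\geqslant4$. Since $drn\geqslant64$ and $r\leqslant n$, we have $n\geqslant8/\sqrt d$ and $n+r\geqslant16/\sqrt d$. Let $\nu,\nu'$ be local unit normal fields.

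\textit{Grassmannians with $dr\geqslant4$.} We check $(*_1)$. Using the isotropy group, we may assume that $\nu$ is a diagonal matrix with real entries $\nu_1\geqslant\dots\geqslant\nu_r\geqslant0$. Let $C\ne0$ be a skew-Hermitian $r\times r$ matrix supported in the first row and column, and put $z=C\nu$. Together with $0$, these vectors form a subspace of $V$ of dimension $dr-1\geqslant3$. By \eqref{eq:grass},
$$R(z,\nu)=(C\nu\nu^*+\nu\nu^*C,\ -2\nu^*C\nu).$$
If $C$ is diagonal, then $d\geqslant2$ and $r_1=r_2=1$. Otherwise $r_1=2$ and $r_2\leqslant2$. In these two cases \eqref{eq:rank} shows that $\rk R(z,\nu)$ is at least
$$d(n+r-2)\qquad\text{and}\qquad 2d\min(n,\,n+r-4),$$
respectively. Both numbers are at least $16$, so $\rk R(z,\nu)|_V\geqslant14$. Every subspace of $V$ of codimension at most $2$ contains such a $z$. Proposition \ref{prop:star} now applies.

\textit{Real Grassmannians with $r\in\{2,3\}$.} Here $n\geqslant22$. Let $A,A'$ be the shape operators. Identify $\NN$ with $\R^2$ and $V^*$ with $V$, so that a map $b\colon V\to\NN$ is a pair of vectors $(b_1,b_2)$. For example, $\beta_w=(Aw,A'w)$. Put
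$$\tau_z=R(z,\nu)|_V,\qquad\tau'_z=R'(z,\nu')|_V.$$
Let $\Sigma=\so(r)\nu\subseteq V$, and define $\Sigma'$ in the same way for $f'$. These subspaces have dimension at least $r-1$. If $z$ is not orthogonal to $\Sigma$, then the $\so(r)$-component of $R(z,\nu)$ is nonzero. Its $\so(n)$-component has rank at most $2r$, so $\rk R(z,\nu)\geqslant2(n-2r)\geqslant32$ by \eqref{eq:rank}. Thus
\begin{equation}\label{eq:small}
\rk\tau_z\leqslant12\quad\Longrightarrow\quad z\perp\Sigma,
\end{equation}
and likewise for $f'$.

Let $b$ be a map $\beta_w$, or a map $\tau(\omega)$ at a point where $\Omega=0$. Suppose that $b$ is onto. For $z\in\ker b$, parts (1) and (3) of Lemma \ref{lem:identities} show that $\tau_z$ and $\tau'_z$ each vanish on a subspace of codimension at most $6$. So \eqref{eq:small} gives
\begin{equation}\label{eq:span}
\Sigma+\Sigma'\subseteq\vspan\{b_1,b_2\}\quad\text{whenever $b_1,b_2$ are independent.}
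\end{equation}

We check the conditions of Proposition \ref{prop:criterion}. Condition (c) holds because $z\mapsto\tau_z$ has rank $\dim\kk\nu\geqslant n-1$. For (a), it suffices to work on small open sets on which the dimension of $K=\ker A\cap\ker A'$ and the maximal rank $l$ of the maps $\beta_w$ are constant.

\textit{Case 1: $\codim K\leqslant2$.} By \eqref{eq:gauss}, $\Omega$ is a curvature tensor on $V/K$, so we may assume that $\codim K=2$. For sections $x,y$ of $K$, equation \eqref{eq:codazzi} gives $\tau(x,y)z=-\beta([x,y],z)$ for all $z$. If $K$ were involutive at a point, every $\tau_z$ would vanish on $K$ there, contrary to \eqref{eq:small}. So we can choose $v=[x,y]\notin K$. Lemma \ref{lem:identities}(1) becomes
$$\iip{\beta(w,u)}{\beta(v,z)}=\iip{\beta(w,z)}{\beta(v,u)}\quad\text{for all } w,z,u.$$
This says that $\Omega(v,\cdot,\cdot,\cdot)=0$. Since $V/K$ is a plane, $\Omega=0$.

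\textit{Case 2: $\codim K\geqslant3$.} We claim that, after shrinking the open set and interchanging $f$ and $f'$ if necessary,
\begin{equation}\label{eq:pencil}
A'=cA+\kappa\,s\otimes s
\end{equation}
for smooth functions $c,\kappa$ and a vector field $s$, where one of the following holds:
\begin{enumerate}
\item[(i)] $\kappa=0$ and $s=0$;
\item[(ii)] $\kappa\neq0$, $r=2$, and $s=J\nu=\pm J'\nu'$.
\end{enumerate}
Here $J$ and $J'$ are the complex structures that span the ideals $\so(2)$ of $\kk$ and $\kk'$.

If $l\leqslant1$, Lemma \ref{lem:linear}(2) gives (i). Let $l=2$, and pick a unit vector $s\in\Sigma$. By \eqref{eq:span}, $Aw$ and $A'w$ are dependent modulo $s$ for every $w$. The images of $A$ and $A'$ do not lie in a common plane. So by Lemma \ref{lem:linear}(2), some nontrivial combination of $A$ and $A'$ has image in $\R s$. This gives \eqref{eq:pencil} with $\kappa\ne0$. The planes $\vspan\{Aw,A'w\}$ contain $s$ and are not all equal, so \eqref{eq:span} forces $\Sigma=\Sigma'=\R s$. This is (ii), and the claim follows.

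In both cases $\im A+\R s$ has dimension at least $3$. For generic $z$ we can therefore find $u$ and $w$ with
$$\ip{Aw}{u}=1,\qquad\ip{Aw}{z}=\ip{w}{s}=0.$$
Then $\beta(w,u)=(1,c)$ and $\beta(w,z)=0$. By Lemma \ref{lem:identities}(1), the form $\tau_z-c\tau'_z$ vanishes on $\{Aw,Az,Au,s\}^\perp$. By semicontinuity of the rank,
\begin{equation}\label{eq:eight}
\rk(\tau_z-c\tau'_z)\leqslant8\quad\text{for all }z\in V.
\end{equation}

In case (i), the Codazzi equations give $\tau'_z-c\tau_z=dc\wedge Az$. Hence $(1-c^2)\tau_z$ has rank at most $10$ for all $z$. By \eqref{eq:small}, $c=\pm1$, and so $\Omega=0$.

We show that (ii) is impossible. Let $H=V\cap s^\perp$, which is invariant under $J$ and $J'$. By \eqref{eq:grass}, $R(J\nu,\nu)$ is a fixed nonzero multiple of $J$ plus an element of rank at most $4$, and the same holds for $f'$. So \eqref{eq:eight} with $z=s$ shows that one of the forms $(J\pm cJ')|_V$ has rank at most $16$. Its kernel contains a nonzero vector of $H$, which forces $|c|=1$. After changing the sign of $\nu'$ if necessary, $c=1$. We identify $\nu'$ with $\nu$. Then
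$$D'_w-D_w=\kappa\ip{s}{w}\,s\wedge\nu,\qquad\text{where }(s\wedge\nu)z=\ip{s}{z}\nu-\ip{\nu}{z}s.$$
Equations \eqref{eq:gauss} and \eqref{eq:codazzi} give
\begin{equation}\label{eq:diff}
R'(\omega)-R(\omega)=\kappa\,ds(\omega)\,s\wedge\nu\quad\text{for }\omega\in\Lambda^2H.
\end{equation}
Thus $\kk'\cap R(\Lambda^2H)$ has codimension at most one in $R(\Lambda^2H)$. We distinguish two subcases according to the rank of $\nu$ as a $2\times n$ matrix.

\textit{Suppose that $\nu$ has rank two somewhere}, and hence on an open set. We claim that $R(\Lambda^2H)=\kk$ there. Otherwise some nonzero $T\in\kk$ vanishes on $H$, by Lemma \ref{lem:delta}(1), and then $\rk T\leqslant4$. Identify $(\pp,J)$ with $\C^n$. An element of $\kk$ with nonzero $\so(2)$-component has rank at least $n$. So $T$ is a multiple of $e\wedge e'$, acting $\C$-linearly, for some orthonormal $e,e'\in\R^n$. Since $0\neq TH\subseteq\C\nu$, the vector $\nu$ lies in $\Pi=\C e+\C e'$, and $T$ maps $\Pi\cap H$ onto $\C\nu$. As $T^2$ is a scalar on $\Pi$, it follows that $T\nu\in H$. This means that $\nu$ is a complex multiple of a real vector, so it has rank one. The claim follows.

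Now $\kk\cap\kk'$ is a subalgebra of codimension at most one in the compact Lie algebra $\kk$, so it contains $[\kk,\kk]=\so(n)$. Hence $[\kk,\kk]=[\kk',\kk']$. This subbundle is parallel for both $D$ and $D'$, so $s\wedge\nu$ normalizes it. But the normalizer of $\so(n)$ in $\so(\R^2\otimes\R^n)$ is $\kk$, which has no element of rank $2$. This is a contradiction.

\textit{Suppose that $\nu=\varepsilon\otimes e$ has rank one on the whole open set.} Then $H=H_+\oplus H_-$, where $H_+=\varepsilon\otimes e^\perp$ and $H_-=JH_+$. We have $R(\Lambda^2H)=\so(2)\oplus\so(e^\perp)$, and as above $\so(e^\perp)\subseteq\kk'$. Since $\kk'$ has no element of rank $2$, equation \eqref{eq:diff} shows that $ds(\omega)=0$ whenever $\omega\in\Lambda^2H$ and $R(\omega)$ has no $\so(2)$-component. That component is proportional to the value of the form $J$ on $\omega$. Hence $ds|_H$ is a multiple of $J|_H$. On the other hand, $\kappa\,ds|_H=(\tau'_s-\tau_s)|_H$ has rank at most $8$ by \eqref{eq:eight}. So $ds|_H=0$.

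The vectors $Ax=-D_x\nu$ are tangent at $\nu$ to the holonomy-invariant cone of matrices of rank one. They are thus orthogonal to $H_-$, so $AH_-=0$. From $s=J\nu$ we get
$$ds(x,y)=\ip{JAy}{x}-\ip{JAx}{y}.$$
For $x,x'\in H_+$ this gives $\ip{Ax}{x'}=-ds(x,Jx')=0$. Therefore $AH\subseteq\R s$ and $\im A\subseteq\vspan\{s,As\}$, which contradicts $\codim K\geqslant3$. This rules out (ii) and proves condition (a).

It remains to check (b) at an arbitrary point. Write $\tau(\omega)=(a(\omega),a'(\omega))$. The image of $\omega\mapsto a(\omega)$ is $\kk\nu$, which has dimension at least $n-1$. Fix a nonzero $s\in\Sigma$. By \eqref{eq:span} and Lemma \ref{lem:linear}(2), there are a constant $c$ and a $2$-form $\eta$ with $a'(\omega)=c\,a(\omega)+\eta(\omega)s$. Equivalently,
$$\tau'_z=c\tau_z+\ip{s}{z}\eta\quad\text{for all }z\in V.$$
The Bianchi identities of $R$ and $R'$ give $\eta\wedge s=0$, so $\eta=s\wedge t$ for some $t\in V$. Choose $\omega$ with $\eta(\omega)=0$ and $a=a(\omega)\notin\vspan\{s,t\}$. Then choose $z\perp a$ with $\ip{s}{z}\ne0$. Lemma \ref{lem:identities}(3), applied to $b=(a,ca)$, shows that the form
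$$\tau_z-c\tau'_z=(1-c^2)\tau_z-c\ip{s}{z}\eta$$
vanishes on $a^\perp$. Since $\rk\tau_z>12$ by \eqref{eq:small} and $\rk\eta\leqslant2$, we get $c=\pm1$. Then $\eta$ vanishes on $a^\perp$, and $\eta=0$ by the choice of $a$. So $\tau'_z=c\tau_z$ for all $z$, with $c=\pm1$. This is (b).
\end{proof}

\section{Classification of intrinsically homogeneous hypersurfaces}\label{sec:hom}

We now apply the rigidity theorems to the local isometries of a single submanifold.

\begin{theorem}\label{thm:hom}
Let $S$ be a connected locally homogeneous Riemannian manifold, and let $f\colon S\to M$ be an isometric immersion of codimension $q\geqslant1$. Suppose that $\delta(M)>14q$, or that $q=1$ and $M$ is as in Theorem \ref{thm:hyp}. Then $f(S)$ is an open part of an orbit of a connected Lie group of isometries of $M$. If $q=1$, the group can be chosen closed, and so $f(S)$ is an open part of a homogeneous hypersurface.

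In particular, the intrinsically homogeneous hypersurfaces of such a space $M$ are exactly the open parts of the codimension-one orbits of its cohomogeneity-one actions. These actions are classified in \cite{Kol} if $M$ is irreducible of compact type and in \cite{SS} if $M$ is of noncompact type.
\end{theorem}

\begin{proof}
On a locally homogeneous manifold, the germs of Killing fields span each tangent space and form a locally constant sheaf \cite{Sin,Nom}. Let $\phi_t$ be the local flow of a Killing field near $p\in S$. By Theorem \ref{thm:main} or Theorem \ref{thm:hyp}, there are isometries $F_t$ of $M$ with $f\circ\phi_t=F_t\circ f$ near $p$. The differential of $F_t$ at $f(p)$ is given by $d\phi_t$ on $V$. On $N$ it is determined by its action on the vectors $(R(x,y)z)^\perp$, which span $N$. So $F_t$ is unique and depends smoothly on $t$. Thus every germ of a Killing field of $S$ is induced by a Killing field of $M$. That field is unique, since no nonzero element of $\kk$ vanishes on $V$.

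It follows that the Lie algebra $\mathfrak h$ of Killing fields of $M$ that are tangent to $f$ near $p$ does not depend on $p$, and that it spans $df(T_pS)$. Hence $f(S)$ is open in an orbit of the corresponding connected group $G$.

Let $q=1$. The closure $\overline G$ normalizes $G$. Suppose that $\overline G$ were transitive. Then all orbits of $G$ would be hypersurfaces. Their unit normal field is geodesic, so its dual $1$-form is closed. As $M$ is simply connected, this form is the differential of a nonconstant $G$-invariant function. Such a function is also $\overline G$-invariant, which is a contradiction. So $\overline G$ acts with cohomogeneity one, and $f(S)$ is open in one of its orbits.
\end{proof}

\begin{remark}
The conclusion fails in complex hyperbolic spaces. Lohnherr's homogeneous minimal ruled hypersurface \cite{LR} is swept out by a totally geodesic complex hyperplane $B$ under a one-parameter group of isometries. It is an immersion $f_0$ of the kind used in the proof of Theorem \ref{thm:main}(2). The immersions $f_\varphi$ induce the same homogeneous metric, but their mean curvature is a nonzero constant multiple of $\varphi'(t)/|Y_p|$, which is in general not constant.
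\end{remark}

\end{document}
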